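# Intersections of orbits of finite étale maps, and a conjecture of Sano

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f,g$ be finite étale endomorphisms of a variety in characteristic zero, and let $P,Q$ be points with infinite orbits. We show that, up to a finite set, the solutions of $f^m(P)=g^n(Q)$ form finitely many arithmetic progressions and finitely many explicit exponential families. The former come from common iterates on an invariant subvariety, and the latter from Baumslag–Solitar relations. This proves a conjecture of Sano and answers a question of Bell, Ghioca and Tucker. We also refine Sano's estimate for the growth of heights to an asymptotic formula.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic zero and $\mathbb N=\{0,1,2,\dots\}$. A variety is a reduced separated scheme of finite type over a field. For endomorphisms $f,g$ of a variety $X$ and points $P,Q$, put
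$$O_f(P)=\{f^m(P):m\in\mathbb N\},\qquad S=S_{f,g}(P,Q)=\{(m,n)\in\mathbb N^2: f^m(P)=g^n(Q)\}.$$
A *progression* is a set $\{(m_0+a\ell,n_0+b\ell):\ell\in\mathbb N\}$ with $m_0,n_0,a,b\in\mathbb N$.

### Previous results

Let $f$ be a surjective endomorphism of a smooth projective variety over $\overline{\mathbb Q}$, and let $h_H\ge1$ be an ample height. The arithmetic degree $\alpha_f(P)=\lim h_H(f^n(P))^{1/n}$ exists by Kawaguchi–Silverman [KS]. Sano [San, Theorem 1.1] proved that if $\alpha_f(P)>1$, then
$$h_H(f^n(P))\asymp n^{t_f(P)}\alpha_f(P)^n\quad\text{for some }t_f(P)\in\mathbb N.\tag{1}$$
He deduced [San, Theorem 1.2] that, for étale $f$ and $g$, the set $S$ is a finite union of progressions provided that
$$\alpha_f(P)^a=\alpha_g(Q)^b>1\ \text{ for some integers }a,b\ge1,\qquad t_f(P)=t_g(Q).\tag{2}$$
He conjectured [San, Conjecture 4.6] that it suffices to assume $\alpha_f(P),\alpha_g(Q)>1$, and that $S$ is then finite unless (2) holds.

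Earlier, Bell, Ghioca and Tucker [BGT2, Theorem 5.11.0.1] treated étale maps of a projective variety satisfying $f^*H\equiv\delta_fH$ and $g^*H\equiv\delta_gH$, with $H$ ample and $\delta_f=\delta_g>1$. They asked about arbitrary $\delta_f,\delta_g>1$ [BGT2, Question 5.11.0.4]; see [San, Conjecture 4.3].

Without a matching condition such as (2), results are known for special classes of maps.

- Ghioca and Nguyen [GN] showed that $S$ is a finite union of progressions for non-preperiodic points of affine-linear maps and of self-maps of semiabelian varieties. They assume that no eigenvalue of the linear parts is a root of unity.
- Abboud [Abb] showed that two loxodromic automorphisms of a normal affine surface in characteristic zero share an iterate if two of their orbits have infinite intersection.
- Ghioca, Tucker and Zieve [GTZ] had proved the same for nonlinear polynomials in one variable. These maps are ramified and are not covered here.

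Describing $S$ in general is also a case of G.-R. Zhang's recent [Zha, Question 1.16(ii)].

### New results

Our main theorem has no hypothesis on heights, degrees, dimension, smoothness or projectivity. It applies to every pair of automorphisms of a variety, and to every pair of étale endomorphisms of a projective variety. Write $[\ell]_q=1+q+\dots+q^{\ell-1}$, with $[0]_q=0$.

**Theorem A.** *Let $f,g$ be finite étale endomorphisms of a variety $X$ over $k$. Let $P,Q\in X(k)$ be points such that $O_f(P)$ and $O_g(Q)$ are infinite. Then $S$ is the union of a finite set and finitely many families of the following types, where $a,b\ge1$ and $q\ge2$ are integers.*

| Type | Family ($\ell\in\mathbb N$) | Relation |
|---|---|---|
| I | $(m_0+a\ell,\ n_0+b\ell)$ | $f^a=g^b$ |
| II | $(m_0+a\ell,\ n_0+b[\ell]_q)$ | $f^a\circ g^b=g^{qb}\circ f^a$ |
| II′ | $(m_0+a[\ell]_q,\ n_0+b\ell)$ | $g^b\circ f^a=f^{qa}\circ g^b$ |

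*The families can be chosen with the following property. For each family, the Zariski closure $Y$ of the corresponding points $f^m(P)$ is irreducible of positive dimension, $f^a(Y)=g^b(Y)=Y$, and the listed relation holds on $Y$.*

**Corollary B.** *Let $f,g$ be finite étale endomorphisms of an irreducible variety $X$ over $k$, and let $P,Q\in X(k)$.*

1. *(Sano's conjecture.) Suppose that $X$ is normal and projective over $\overline{\mathbb Q}$ and that $\alpha_f(P),\alpha_g(Q)>1$. Then $S$ is a finite union of progressions, and $S$ is finite unless (2) holds.*
2. *(The question of Bell, Ghioca and Tucker.) Suppose that $X$ is projective and that $f^*H_1-H_1$ and $g^*H_2-H_2$ are ample for some ample $\mathbb R$-divisors $H_1,H_2$. If $P$ and $Q$ are not both preperiodic, then $S$ is a finite union of progressions.*
3. *(Common iterates.) Suppose that $O_f(P)$ is Zariski dense and that $O_f(P)\cap O_g(Q)$ is infinite. Then one of the three relations in Theorem A holds on $X$. If the first dynamical degrees $\lambda_1(f),\lambda_1(g)$ both exceed $1$, then $f^a=g^b$ for some $a,b\ge1$.*

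The exception in part 2 is necessary, since $S=\mathbb N^2$ when $P=Q$ is a common fixed point.

We also sharpen (1). This refinement is elementary, and it defines $t_f(P)$ for normal $X$.

**Theorem C.** *Let $f$ be a surjective endomorphism of an irreducible normal projective variety over $\overline{\mathbb Q}$, let $H$ be ample, and suppose that $\alpha_f(P)>1$. Then*
$$h_H(f^n(P))=\bigl(\Phi(n)+O(1/n)\bigr)\,n^{t_f(P)}\alpha_f(P)^n,$$
*where $t_f(P)\in\mathbb N$ and $\Phi(n)=\sum_{j=1}^Jc_j\zeta_j^n$ with $|\zeta_j|=1$. The function $\Phi$ is real-valued and $\inf_{n\in\mathbb N}\Phi(n)>0$.*

For uniform upper bounds on heights in terms of $\lambda_1(f)$, valid for rational maps, see Hu–Song [HS].

### Sharpness

Let $R$ be a non-torsion point of an elliptic curve $E$ over $\overline{\mathbb Q}$.

- Take $f(z)=qz+R$, $g(z)=z+R$ and $P=Q=0$. Then $S=\{(\ell,[\ell]_q)\}$, so every $q\geq 2$ occurs in Theorem A. Here $\alpha_f(P)=q^2$ and $\alpha_g(Q)=1$, so both inequalities in Corollary B(1) are needed.
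- On $\mathbb A^1$, take $f(z)=z^2$, $g(z)=z+1$, $P=2$ and $Q=0$. Then $S=\{(m,2^{2^m})\}$, so Theorem A fails for ramified maps.
- On $E^2$, take $f(x,y)=(2x-y,x+2y)$, $P=(R,0)$ and the height $\hat h(x)+2\hat h(y)$. Then $\Phi(n)=(1+\sin^2 n\vartheta)\hat h(R)$ with $\vartheta=\arg(2+i)$. So $\Phi$ need not be periodic.

### Method

We interpolate both orbits $p$-adically, following Bell, Ghioca and Tucker [BGT1]. Near a $p$-adic accumulation point, $S$ lies on an analytic graph $n=\theta(m)$.

The new step is to study the germs $g^{-n}\circ f^m$ attached to the solutions. After a shift of indices, they all fix one point and preserve one formal curve through it. If $\theta$ is not affine, this curve converges under a suitable embedding into $\mathbb C$. Uniformizing its analytic continuation shows that the germs act on it by Möbius transformations. This gives a differential equation for $\theta$, and the unit equation then determines the integer points on its graph.

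## 2. Quoted results

Write $\mathbb Z_p\langle y\rangle$ for the ring of power series over $\mathbb Z_p$ whose coefficients tend to $0$. A function on a disc $s_0+p^\nu\mathbb Z_p$ is *analytic* if it is given there by one convergent power series over a finite extension of $\mathbb Q_p$. By Strassmann's theorem, a nonzero analytic function has finitely many zeros.

We use the uniformization theorem and the following results.

**(T1)** (Cassels [Cas].) A finitely generated domain of characteristic zero embeds in $\mathbb Z_p$ for infinitely many primes $p$.

**(T2)** (Poonen [Poo], refining [BGT1].) Let $p\ge3$ and $F\in\mathbb Z_p\langle y_1,\dots,y_d\rangle^d$, with $F(y)\equiv y\pmod p$. For each $y_0\in\mathbb Z_p^d$ there is $\phi\in\mathbb Z_p\langle s\rangle^d$ such that $\phi(n)=F^n(y_0)$ for all $n\in\mathbb N$.

**(T3)** (Baker, Feldman; a standard consequence of [Bak, Theorem 3.1].) For nonzero algebraic $\lambda,\mu\in\mathbb C$ there are $c,\kappa>0$ such that $|\lambda^n-\mu|\ge cn^{-\kappa}$ whenever $n\ge1$ and $\lambda^n\ne\mu$.

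**(T4)** (The unit equation; Lang [Lan].) Let $\Lambda$ be a finitely generated domain of characteristic zero, and let $0\ne c\in\Lambda$. There are only finitely many $u\in\Lambda$ such that $u$ and $u-c$ are both units.

## 3. Convergence of invariant formal curves

The following lemma is a variant of results of Siegel [Sie] and Pöschel [Pös], and is proved by Siegel's method. We give the proof because we must allow resonances and Jordan blocks.

**Lemma 3.1.** *Let $W$ be a germ of biholomorphism of $(\mathbb C^d,0)$ with linear part $L$. Assume that every eigenvalue of $L$ of modulus $1$ is algebraic. Let $\gamma\in(z\mathbb C[[z]])^d$ satisfy $\gamma'(0)\neq0$ and*
$$W(\gamma(z))=\gamma(\lambda z),$$
*where $\lambda\in\mathbb C^*$ is not a root of unity. Then $\gamma$ converges.*

*Proof.* Write $\gamma=\sum\gamma_nz^n$ and $W(x)=Lx+\sum_{r\ge2}W_r(x,\dots,x)$. Here $W_r$ is $r$-linear of norm at most $B^r$, for some $B\ge1$. For $n\ge2$,
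$$(\lambda^n-L)\gamma_n=\sum W_r(\gamma_{n_1},\dots,\gamma_{n_r}),$$
where the sum runs over all decompositions $n=n_1+\dots+n_r$ with $r\ge2$ and $n_i\ge1$.

Choose $n_0\ge1$ such that $\lambda^n$ is not an eigenvalue of $L$ for $n>n_0$. After rescaling $z$, we have $\|\gamma_n\|\le1$ for $n\le n_0$. Put $e_n=1$ for $n\le n_0$, and $e_n=\max(1,\|(\lambda^n-L)^{-1}\|)$ for $n>n_0$. Set $\sigma_1=\delta_1=1$ and, over the same decompositions,
$$\sigma_n=\sum B^r\sigma_{n_1}\cdots\sigma_{n_r},\qquad \delta_n=e_n\max\ \delta_{n_1}\cdots\delta_{n_r}.$$
By induction, $\|\gamma_n\|\le\sigma_n\delta_n$. The series $\sigma=\sum\sigma_nz^n$ satisfies $\sigma=z+\sum_{r\ge2}(B\sigma)^r$, so it converges by the implicit function theorem. It remains to prove that $\log\delta_n=O(n)$.

Unwinding the recursion gives
$$\delta_n=\prod_v e_{|v|}.$$
Here $v$ runs over the vertices of a rooted tree with $n$ leaves in which every non-leaf has at least two children. The integer $|v|$ is the number of leaves at or below $v$. The tree has fewer than $2n$ vertices. If $|\lambda|\ne1$, the $e_n$ are bounded because $L$ is invertible, and we are done.

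Suppose that $|\lambda|=1$. Since $L\gamma_1=\lambda\gamma_1$, the number $\lambda$ is algebraic. Let $\mu_1,\dots,\mu_d$ be the eigenvalues of $L$, with multiplicity. There are $c,\kappa>0$ such that
$$|\lambda^m-\mu|\ge cm^{-\kappa}\qquad\text{for } m\ge1,\ \mu\in\{1,\mu_1,\dots,\mu_d\},\ \lambda^m\ne\mu .$$
This follows from (T3) if $|\mu|=1$, and is trivial otherwise. For $j\in\mathbb N$ put
$$E_{ij}=\{m\ge1:0<|\lambda^m-\mu_i|<2^{-j}\},\qquad N_j=(2^{j-1}c)^{1/\kappa}.$$
Every element of $E_{ij}$ is at least $N_j$. Two elements $m>m'$ differ by at least $N_j$, because $|\lambda^{m-m'}-1|<2^{1-j}$.

We claim that at most $2n/N_j$ vertices satisfy $|v|\in E_{ij}$. Call these vertices marked. They form a forest under descent. If a marked vertex has at most one child in this forest, then it is the nearest marked ancestor of at least $N_j$ leaves of the original tree (a leaf counts as its own ancestor). So there are at most $n/N_j$ such vertices. In any finite forest, the vertices with at least two children are no more numerous than those with none. This proves the claim.

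By Cramer's rule, there is a constant $C\ge 0$ such that
$$\log_2e_m\le C+\#\{(i,j):m\in E_{ij}\}\qquad\text{for all } m\geq 1.$$
Therefore $\log_2\delta_n\le2Cn+2dn\sum_{j\ge0}N_j^{-1}=O(n)$. ∎

**Lemma 3.2.** *Given $\mu_1,\dots,\mu_d\in\overline{\mathbb Q}_p$, there is a field isomorphism $\iota:\overline{\mathbb Q}_p\to\mathbb C$ such that $|\iota(\mu_i)|\ne1$ for every $\mu_i$ that is transcendental over $\mathbb Q$.*

*Proof.* Embed $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$ in $\mathbb C$, and let $V=\operatorname{Spec}\overline{\mathbb Q}[\mu_1,\dots,\mu_d]$. A transcendental $\mu_i$ is a nonconstant holomorphic function on the connected manifold $V_{\rm reg}(\mathbb C)$. It is therefore an open map, and the closed set $\{|\mu_i|=1\}$ is nowhere dense.

By Baire's theorem, some point avoids these sets and the countably many proper closed subvarieties defined over $\overline{\mathbb Q}$. Evaluation at this point embeds $\overline{\mathbb Q}(\mu_1,\dots,\mu_d)$ in $\mathbb C$. The embedding extends to an isomorphism $\iota$, since $\overline{\mathbb Q}_p$ and $\mathbb C$ are algebraically closed and have the same transcendence degree over this countable field. ∎

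## 4. Rigidity along a formal curve

Let $\mathcal M$ be the group, under composition, of Möbius series $az/(1+bz)$ with $a\ne0$.

We recall two elementary facts, valid when $\lambda\neq0$ is not a root of unity. Every formal series $\lambda z+O(z^2)$ is formally conjugate to $\lambda z$ over its field of coefficients. Every formal series commuting with $\lambda z$ is linear.

Let $X$ be a smooth variety over $\mathbb Q_p$. Let $\gamma\in X(\mathbb Q_p[[z]])$ be a formal arc with $\gamma(0)=x$ and $\gamma'(0)\ne0$. Call a series $w\in z\mathbb Q_p[[z]]$ with $w'(0)\ne0$ *admissible* if there are finite étale maps $F,G:X\to X$ such that
$$F\circ\gamma=G\circ\gamma\circ w.\tag{3}$$

**Proposition 4.1.** *Suppose that some admissible $w_0$ has a multiplier $\lambda=w_0'(0)$ that is not a root of unity. Then there is $u\in z+z^2\mathbb Q_p[[z]]$ such that $u\circ w\circ u^{-1}\in\mathcal M$ for every admissible $w$.*

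*Proof.* Choose $u$ with $u\circ w_0\circ u^{-1}=\lambda z$, and replace $\gamma$ by $\gamma\circ u^{-1}$. Now $w_0(z)=\lambda z$, and we must show that every admissible series lies in $\mathcal M$. This can be checked after any embedding of $\mathbb Q_p$ in $\mathbb C$.

*Step 1: convergence.* Let $F_0,G_0$ correspond to $w_0$. Apply Lemma 3.2 to the eigenvalues of $(dG_0)_x^{-1}(dF_0)_x$, and extend scalars to $\mathbb C$ by the resulting $\iota$. The holomorphic germ $W_0=G_0^{-1}\circ F_0$ fixing $x$ satisfies $W_0(\gamma(z))=\gamma(\lambda z)$. By Lemma 3.1, $\gamma$ converges.

*Step 2: global automorphisms.* Let $\pi:(M,\tilde x)\to(X(\mathbb C),x)$ be the universal cover of the connected component containing $x$. Let $\tilde\gamma$ be the lift of $\gamma$ at $\tilde x$.

Let $w,F,G$ satisfy (3). Since $F$ and $G$ are finite étale, both $F\circ\pi$ and $G\circ\pi$ are universal coverings of the component containing $F(x)=G(x)$. Hence there is a biholomorphism $\widetilde W:M\to M$ fixing $\tilde x$ such that $G\circ\pi\circ\widetilde W=F\circ\pi$. Since $G\circ\pi$ is a local isomorphism, (3) gives
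$$\widetilde W\circ\tilde\gamma=\tilde\gamma\circ w.\tag{4}$$
As $\tilde\gamma$ is a convergent immersion, $w$ converges, and $\widetilde W$ preserves the germ of curve parametrized by $\tilde\gamma$.

*Step 3: analytic continuation of the curve.* Let $\mathcal G$ be the set of pairs $(y,C)$, where $y\in M$ and $C$ is a germ at $y$ of a smooth complex curve in $M$. For each locally closed smooth curve $V\subset M$, identify the subset $\{(y,V_y):y\in V\}$ of $\mathcal G$ with $V$. These subsets form a basis of a topology and give $\mathcal G$ a one-dimensional complex atlas.

This topology is Hausdorff. Germs at different points are separated in $M$. Two different smooth germs at the same point have representatives that meet only at that point, and these representatives define disjoint open subsets of $\mathcal G$.

Let $o\in\mathcal G$ be the germ defined by $\tilde\gamma$, and let $\Sigma$ be its connected component. Then $\Sigma$ is a Riemann surface that does not depend on $w$. Every biholomorphism of $M$ acts biholomorphically on $\mathcal G$. By (4), each $\widetilde W$ fixes $o$, so it induces an automorphism of $\Sigma$.

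*Step 4: uniformization.* Let $\rho:(\Omega,0)\to(\Sigma,o)$ be the universal cover, where $\Omega$ is the unit disc, $\mathbb C$ or $\mathbb P^1(\mathbb C)$. The local parametrization of $\Sigma$ given by $\tilde\gamma$ equals $\rho\circ\chi$ for an invertible germ $\chi$ of $(\mathbb C,0)$.

The automorphism of $\Sigma$ induced by $\widetilde W$ lifts to an automorphism of $\Omega$ fixing $0$. By (4), its germ at $0$ is $\chi\circ w\circ\chi^{-1}$. All automorphisms of $\Omega$ are Möbius transformations, so
$$\chi\circ w\circ\chi^{-1}\in\mathcal M\qquad\text{for every admissible }w.$$

In particular, $\chi\circ w_0\circ\chi^{-1}\in\mathcal M$ has multiplier $\lambda\ne1$. It is therefore conjugate within $\mathcal M$ to $\lambda z$. So there is $\beta\in\mathcal M$ such that $\beta\circ\chi$ commutes with $\lambda z$, and is thus linear. Hence $\chi\in\mathcal M$, and every admissible $w$ lies in $\mathcal M$. ∎

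## 5. Proof of Theorem A

Both orbits are infinite, so both projections $S\to\mathbb N$ are injective.

### 5.1. Reductions and interpolation

Put $X_0=X$, and let $X_{i+1}$ be the singular locus of $X_i$ with its reduced structure. Since $f$ and $g$ are étale, induction gives $f^{-1}(X_i)=g^{-1}(X_i)=X_i$ as schemes. Both maps therefore restrict to finite étale endomorphisms of each smooth variety $X_i\setminus X_{i+1}$. If $P$ and $Q$ lie in different strata, then $S$ is empty. So we may assume that $X$ is smooth.

Choose a finitely generated ring $R\subset k$ and a smooth separated model $\mathcal X$ of finite type over $R$, such that $f,g$ extend to finite étale maps and $P,Q$ extend to sections. By (T1), embed $R$ in $\mathbb Z_p$ with $p\ge3$. All points of both orbits are defined over $\operatorname{Frac}R$, so we may compute $S$ over $\mathbb Q_p$.

We now argue as in [BGT1]. The completed local ring of $\mathcal X_{\mathbb Z_p}$ at a point $\bar x\in\mathcal X(\mathbb F_p)$ is $\mathbb Z_p[[Z_1,\dots,Z_d]]$. The coordinates $y_i=Z_i/p$ identify the residue disc of $\bar x$ with $\mathbb Z_p^d$. An iterate of $f$ fixing $\bar x$ acts on this disc by an element of $\mathbb Z_p\langle y\rangle^d$ whose reduction modulo $p$ is an affine map. That affine map is invertible because $f$ is étale, so it has finite order.

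Since $\mathcal X(\mathbb F_p)$ is finite, there is $N\ge1$ such that $f^N$ preserves the residue disc of every $f$-periodic $\bar x$ and is congruent there to the identity modulo $p$. We choose $N$ so that the same holds for $g$.

Choose $N_0$ such that the reductions of $f^{N_0}(P)$ and $g^{N_0}(Q)$ are periodic. Up to a finite set, $S$ is the union of the sets
$$(i,j)+N\cdot S_{f^N,g^N}(f^i(P),g^j(Q)),\qquad N_0\le i,j<N_0+N.$$
It suffices to prove the theorem for each infinite piece. We may therefore assume that:

- $S$ is infinite;
- $P$ and $Q$ lie in one residue disc;
- $f$ and $g$ preserve this disc and are congruent on it to the identity modulo $p$.

By (T2), there are $\phi,\psi\in\mathbb Z_p\langle s\rangle^d$ with $\phi(m)=f^m(P)$ and $\psi(n)=g^n(Q)$. By continuity,
$$f^j(\phi(s))=\phi(s+j),\qquad g^j(\psi(t))=\psi(t+j)\qquad(s,t\in\mathbb Z_p,\ j\in\mathbb N).\tag{5}$$
The derivative $\phi'$ vanishes nowhere. Indeed, if $\phi'(s)=0$, then (5) gives $\phi'(s+j)=0$ for all $j$. Then $\phi$ is constant, although $O_f(P)$ is infinite. Likewise $\psi'$ vanishes nowhere.

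A regular function on an affine neighbourhood of $\bar x$ restricts to an element of $\mathbb Z_p\langle y\rangle$ on the residue disc. By Strassmann's theorem, a Zariski closed set that contains infinitely many points of one of the two orbits contains that whole orbit. Since the orbits have infinite intersection, all infinite subsets of either orbit have the same Zariski closure $Y$. This also holds over $k$, because the closure of a set of rational points commutes with field extension.

It follows that $Y$ is irreducible of positive dimension and is mapped into itself by $f$ and $g$. These maps are finite, so $f(Y)=g(Y)=Y$.

### 5.2. The local graph

Since $\mathbb Z_p^2$ is compact, it suffices to prove the following. Every accumulation point $(s_0,t_0)$ of $S$ in $\mathbb Z_p^2$ has a neighbourhood in which $S$ is the union of a finite set and one family as in Theorem A.

Fix such a point. Then $\phi(s_0)=\psi(t_0)$. Choose a coordinate with $\psi_i'(t_0)\ne0$, and define $\theta=\psi_i^{-1}\circ\phi_i$ near $s_0$, with $\theta(s_0)=t_0$. Every solution of $\phi(s)=\psi(t)$ near $(s_0,t_0)$ satisfies $t=\theta(s)$. The zeros of $\phi-\psi\circ\theta$ therefore accumulate at $s_0$, so near $s_0$ we have
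$$\phi=\psi\circ\theta.\tag{6}$$
In particular $\theta'(s_0)\neq0$.

On every sufficiently small disc $D=s_0+p^\nu\mathbb Z_p$, the functions $\theta$ and $1/\theta'$ are analytic, and $\theta$ is a bijection onto a disc $D'$ with analytic inverse. Moreover,
$$S\cap(D\times D')=\{(m,\theta(m)):m\in T\},\qquad T=\{m\in\mathbb N\cap D:\theta(m)\in\mathbb N\}.$$
The set $T$ is infinite, and remains so when $D$ is shrunk around $s_0$. Since $\theta$ is injective, $\theta(m)\to+\infty$ as $m\to+\infty$ in $T$. Exchanging $(f,P)$ with $(g,Q)$ replaces $\theta$ by $\theta^{-1}$.

### 5.3. A differential equation

Let $\operatorname{Sch}(u)=u'''/u'-\frac32(u''/u')^2$ be the Schwarzian derivative. It satisfies
$$\operatorname{Sch}(u\circ v)=(\operatorname{Sch}(u)\circ v)\,v'^2+\operatorname{Sch}(v).$$
Two series with nonzero linear term have the same Schwarzian if and only if one is a Möbius function of the other.

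**Lemma 5.1.** *There are constants $A,B\in\mathbb Q_p$ such that $\operatorname{Sch}(\theta)+B\,\theta'^2=A$ on $D$.*

*Proof.* If $\theta$ is affine, take $A=B=0$. Otherwise $\theta'$ takes each value only finitely often on $D$.

For $s\in D$ put $\theta_s(z)=\theta(s+z)-\theta(s)\in z\mathbb Q_p[[z]]$. Fix $m_1\in T$ and put $n_1=\theta(m_1)$. Let $\gamma$ be the formal arc $\gamma(z)=\phi(m_1+z)$. By (6), $\gamma(z)=\psi(n_1+\theta_{m_1}(z))$.

Let $T'$ be the infinite set of $m\in T$ with $m\ge m_1$ and $\theta(m)\ge n_1$. For $m\in T'$ put $n=\theta(m)$ and $w_m=\theta_{m_1}^{-1}\circ\theta_m$. By (5) and (6),
$$f^{m-m_1}(\gamma(z))=\phi(m+z)=\psi(n+\theta_m(z))=g^{n-n_1}(\gamma(w_m(z))).$$
So $w_m$ is admissible, with multiplier $\theta'(m)/\theta'(m_1)$. These multipliers take infinitely many values, whereas $\mathbb Q_p$ contains only finitely many roots of unity. Proposition 4.1 therefore gives a single series $u$ such that $u\circ w_m\circ u^{-1}\in\mathcal M$ for all $m\in T'$.

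Put $v=u\circ\theta_{m_1}^{-1}$, and define formal series $A=\operatorname{Sch}(u)$ and $B=\operatorname{Sch}(v)$. For $m\in T'$, the series $v\circ\theta_m$ is a Möbius function of $u$. Hence, for all $s\in T'$,
$$B(\theta_s(z))\,\theta'(s+z)^2+\operatorname{Sch}(\theta)(s+z)=A(z).\tag{7}$$
The coefficient of each power of $z$ in (7) is an analytic function of $s\in D$. By Strassmann's theorem, (7) is an identity in $\mathcal A[[z]]$, where $\mathcal A$ is the ring of analytic functions on $D$.

Apply the derivation $\partial_z-\partial_s$ to (7). It kills $h(s+z)$ for every $h\in\mathcal A$, and it sends $\theta_s(z)$ to $\theta'(s)$. We obtain
$$B'(\theta_s(z))\,\theta'(s)\,\theta'(s+z)^2=A'(z).$$
Suppose that $B'\ne0$, with lowest term $cz^r$. Comparing coefficients of $z^r$ shows that $c\,\theta'(s)^{r+3}$ is constant on $D$. This is impossible, because $\theta'$ takes infinitely many values. So $B'=0$, and then $A'=0$. Setting $z=0$ in (7) finishes the proof. ∎

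### 5.4. The shape of $\theta$

**Lemma 5.2.** *After shrinking $D$, and possibly exchanging $(f,P)$ with $(g,Q)$, either $\theta$ is affine or*
$$\theta(s)=c_0+c\exp(\omega(s-s_0)),$$
*where $c_0,c,\omega\in\overline{\mathbb Q}_p$, $c\omega\ne0$, and $|\omega p^\nu|_p<p^{-1/(p-1)}$.*

*Proof.* Write $A=-\omega_1^2/2$ and $B=-\omega_2^2/2$ with $\omega_i\in\overline{\mathbb Q}_p$. Define
$$\xi(s)=\begin{cases}\exp(\omega_1(s-s_0))&\text{if }\omega_1\ne0,\\ s&\text{if }\omega_1=0,\end{cases}\qquad
\eta(s)=\begin{cases}\exp(\omega_2(\theta(s)-t_0))&\text{if }\omega_2\ne0,\\ \theta(s)&\text{if }\omega_2=0.\end{cases}$$
Shrink $D$ so that the exponentials converge and $\xi,\eta$ are analytic and injective. By Lemma 5.1, $\operatorname{Sch}(\xi)=A=\operatorname{Sch}(\eta)$. So $\eta$ is a Möbius function of $\xi$, and one of the following holds on $D$:
$$\text{(a)}\quad\eta=c_0+c\,\xi\ \text{ with }c\ne0;\qquad\qquad\text{(b)}\quad(\xi-c_1)(\eta-c_2)=c_3\ \text{ with }c_3\ne0.$$

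The integers in $D$ form one coset of $p^\nu\mathbb Z$. So if $\omega_1\ne0$, the values $\xi(m)$ for $m\in T$ lie in one coset of a cyclic multiplicative group. The same holds for the values $\eta(m)$ if $\omega_2\ne0$. We can therefore choose a finitely generated ring $\Lambda\subset\overline{\mathbb Q}_p$ such that:

- it contains $\xi(m)$ and $\eta(m)$ for all $m\in T$;
- the nonzero constants in (a) or (b) are units of $\Lambda$;
- all $\xi(m)$ are units if $\omega_1\ne0$, and all $\eta(m)$ are units if $\omega_2\ne0$.

Suppose that (b) holds. Then $\xi(m)-c_1$ and $\eta(m)-c_2$ are units for all $m\in T$. If $\omega_1\ne0$, then (T4) forces $c_1=0$, and replacing $\omega_1$ by $-\omega_1$ puts us in case (a). The same argument applies if $\omega_2\neq0$. If $\omega_1=\omega_2=0$, then $(m-c_1)(\theta(m)-c_2)=c_3$ for all $m\in T$. Embedding $\Lambda$ in $\mathbb C$ and letting $m\to\infty$ gives a contradiction.

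So we may assume (a). There are four cases.

- If $\omega_1=\omega_2=0$, then $\theta$ is affine.
- If $\omega_1\omega_2\ne0$, then (T4) forces $c_0=0$. Taking logarithmic derivatives gives $\omega_2\theta'=\omega_1$, so $\theta$ is affine.
- If $\omega_1\ne0=\omega_2$, then $\theta$ has the stated exponential form.
- If $\omega_1=0\ne\omega_2$, then $\theta^{-1}$ has that form. ∎

### 5.5. The integer points

**Lemma 5.3.** *In the situation of Lemma 5.2, there are $m_0\in T$ and integers $a,b,q\ge1$ such that $T$ is the union of $m_0+a\mathbb N$ and a finite set, and such that, with $n_0=\theta(m_0)$,*
$$\theta(s+a)-n_0=q(\theta(s)-n_0)+b\qquad\text{for all }s\in D.\tag{8}$$

*Proof.* Suppose first that $\theta$ is affine. Its slope $\theta'$ is then a positive rational number. Take any $m_0\in T$ and $q=1$. Let $a$ be the least positive element of $p^\nu\mathbb Z$ such that $b=a\theta'$ is an integer. These choices work.

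Now suppose that $\theta(s)=c_0+c\exp(\omega(s-s_0))$. We first show that $c_0\in\mathbb Q$. The numbers $\theta(m)-c_0$, for $m\in T$, are distinct units of a finitely generated ring $\Lambda$. Let $\tau$ be any abstract field automorphism of $\overline{\mathbb Q}_p$. Since $\theta(m)$ is an integer, $\theta(m)-\tau(c_0)=\tau(\theta(m)-c_0)$ is a unit of $\tau(\Lambda)$. Applying (T4) to the ring generated by $\Lambda$ and $\tau(\Lambda)$ gives $\tau(c_0)=c_0$. As $\tau$ is arbitrary, $c_0\in\mathbb Q$.

Choose $m_0\in T$ with $n_0=\theta(m_0)>c_0$, and put $c'=n_0-c_0\in\mathbb Q_{>0}$. Then
$$\theta(m_0+j)=n_0+c'(\exp(\omega j)-1)\qquad(j\in p^\nu\mathbb Z_p).\tag{9}$$
The integers $j\in p^\nu\mathbb Z$ with $\exp(\omega j)\in\mathbb Q_{>0}$ form a group. By (9), this group contains $m-m_0$ for all large $m\in T$. So it equals $r\mathbb Z$ for some $r\ge1$.

Put $q_0=\exp(\omega r)\in\mathbb Q_{>0}$. By (9), infinitely many positive powers of $q_0$ have bounded denominator, so $q_0$ is an integer. The exponential is injective on its disc of convergence, so $q_0\ge2$.

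For $\ell\in\mathbb N$, we have $m_0+r\ell\in T$ if and only if $q_0^\ell\equiv1$ modulo the denominator of $c'$. This holds for some $\ell>0$, so it holds exactly for the multiples of some $\ell_0\ge1$. Put
$$a=r\ell_0,\qquad q=q_0^{\ell_0},\qquad b=c'(q-1).$$
These are positive integers, $T$ has the stated form, and (8) follows from (9). ∎

### 5.6. Conclusion

By (8) and induction, $\theta(m_0+a\ell)=n_0+b[\ell]_q$. So $S\cap(D\times D')$ is the union of a finite set and one family. This family has type I if $q=1$ and type II if $q\ge2$. If the two maps were exchanged in Lemma 5.2, type II becomes type II′.

It remains to prove the relation on $Y$. By (5), (6) and (8),
$$f^a(\psi(n_0+t))=\psi(n_0+qt+b)$$
for $t\in D'-n_0$. Both sides are analytic on $\mathbb Z_p$, so the identity holds for all $t\in\mathbb Z_p$. If $q=1$, it says that $f^a=g^b$ on $\psi(\mathbb Z_p)$. In general it gives
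$$f^ag^b(\psi(n_0+t))=\psi(n_0+qt+qb+b)=g^{qb}f^a(\psi(n_0+t)).$$
So the required relation holds on $O_g(Q)$, and hence on its Zariski closure $Y$. This proves Theorem A. ∎

## 6. Proof of Theorem C

Normalize $h_H\ge1$ and put $u_n=h_H(f^n(P))$. The classes $(f^n)^*H$ span a finite-dimensional subspace of $\operatorname{Pic}(X)_{\mathbb Q}$ [KS, proof of Theorem 3]. So there is a monic polynomial $\chi$ with $\chi(f^*)H=0$. By functoriality of heights, the sequence $\chi(\sigma)u$ is bounded, where $\sigma$ is the shift operator.

Let $\mathcal P$ be the space of complex sequences of at most polynomial growth. For every $\lambda\in\mathbb C$, the operator $\sigma-\lambda$ maps $\mathcal P$ onto itself. Indeed, a preimage of $(e_n)$ is given by
$$\sum_{0\le j<n}\lambda^{n-1-j}e_j\quad\text{if }|\lambda|\le1,\qquad\qquad-\sum_{j\ge0}\lambda^{-j-1}e_{n+j}\quad\text{if }|\lambda|>1.$$
Hence $u$ is the sum of an element of $\mathcal P$ and a linear recurrence sequence. Since $\alpha_f(P)>1$, the recurrence sequence involves a root of modulus greater than $1$. Collecting its dominant terms gives
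$$u_n=(\Phi(n)+O(1/n))\,n^t\rho^n,\qquad \Phi(n)=\sum_{j=1}^Jc_j\zeta_j^n,$$
with $\rho>1$, $t\in\mathbb N$, $J\ge1$, nonzero $c_j$, and distinct $\zeta_j$ of modulus $1$.

The Vandermonde matrix of the $\zeta_j$ is invertible. So $\max_{0\le i<J}|\Phi(n+i)|$ is bounded below by a positive constant independent of $n$. Also, a large multiple of $H$ minus $f^*H$ is ample, so $u_{n+1}\le Cu_n$ for some $C\ge1$. Hence there is $c>0$ such that, for large $n$,
$$u_n\ge C^{-J}\max_{0\le i<J}u_{n+i}\ge c\,n^t\rho^n.$$
In particular $\rho=\alpha_f(P)$.

Finally, choose integers $N_i\to\infty$ with $\zeta_j^{N_i}\to1$ for all $j$. For each fixed $n$,
$$\Phi(n)=\lim_{i\to\infty}\frac{u_{n+N_i}}{(n+N_i)^t\rho^{n+N_i}},$$
which is real and at least $c$. ∎

## 7. Proof of Corollary B

**(1)** Both orbits are infinite, so Theorem A applies. Along a family of type II we would have
$$h_H\bigl(g^{n_0+b[\ell]_q}(Q)\bigr)=h_H\bigl(f^{m_0+a\ell}(P)\bigr)\le C^{\ell+1}$$
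for some constant $C$. Since $\ell/[\ell]_q\to0$, this gives $\alpha_g(Q)=1$, a contradiction. Type II′ is excluded in the same way. So $S$ is a finite union of progressions.

If $S$ is infinite, it contains a family of type I. Comparing heights along this family by Theorem C gives
$$\ell^{t_f(P)}\alpha_f(P)^{a\ell}\asymp\ell^{t_g(Q)}\alpha_g(Q)^{b\ell}.$$
Hence $\alpha_f(P)^a=\alpha_g(Q)^b$ and $t_f(P)=t_g(Q)$.

**(2)** Suppose that exactly one of the points is preperiodic, say $P$. Then only finitely many $n$ occur in $S$. For each of them, the corresponding $m$ form a single point or an arithmetic progression, so the claim holds.

Otherwise Theorem A applies. Suppose that a family of type II occurs. Let $e=\dim Y\ge1$ and $\delta=\deg(g^b|_Y)$. Taking degrees in the relation on $Y$ gives $\delta=\delta^q$, so $\delta=1$. On the other hand,
$$(g^b)^*H_2-H_2=\sum_{0\le i<b}(g^i)^*(g^*H_2-H_2)$$
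is ample. By the projection formula,
$$\delta\,(H_2^e\cdot Y)=\bigl(((g^b)^*H_2)^e\cdot Y\bigr)>(H_2^e\cdot Y),$$
a contradiction. Type II′ is excluded symmetrically.

**(3)** Since $S$ is infinite, Theorem A provides at least one family, with closure $Y$. All but finitely many points of $O_f(P)$ lie in $\bigcup_{0\le i<a}f^i(Y)$. Density forces $\dim Y=\dim X$, so $Y=X$.

In type II, $f^a$ is a finite surjective semiconjugacy from $g^b$ to $g^{qb}$. Dynamical degrees are invariant under dominant generically finite semiconjugacies, and $\lambda_1(g^j)=\lambda_1(g)^j$ [DN, Dan]. Thus $\lambda_1(g)^b=\lambda_1(g)^{qb}$, so $\lambda_1(g)=1$. Similarly, type II′ forces $\lambda_1(f)=1$. If both dynamical degrees exceed $1$, the family therefore has type I, and $f^a=g^b$. ∎

## References

[Abb] M. Abboud, *Intersection of orbits of loxodromic automorphisms of affine surfaces*, arXiv:2409.07826.

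[Bak] A. Baker, *Transcendental Number Theory*, Cambridge University Press, 1975.

[BGT1] J. P. Bell, D. Ghioca, T. J. Tucker, *The dynamical Mordell–Lang problem for étale maps*, Amer. J. Math. 132 (2010), 1655–1675.

[BGT2] J. P. Bell, D. Ghioca, T. J. Tucker, *The Dynamical Mordell–Lang Conjecture*, Math. Surveys Monogr. 210, AMS, 2016.

[Cas] J. W. S. Cassels, *An embedding theorem for fields*, Bull. Austral. Math. Soc. 14 (1976).

[Dan] N.-B. Dang, *Degrees of iterates of rational maps on normal projective varieties*, Proc. London Math. Soc. 121 (2020).

[DN] T.-C. Dinh, V.-A. Nguyên, *Comparison of dynamical degrees for semi-conjugate meromorphic maps*, Comment. Math. Helv. 86 (2011).

[GN] D. Ghioca, K. D. Nguyen, *The orbit intersection problem for linear spaces and semiabelian varieties*, arXiv:1604.02529.

[GTZ] D. Ghioca, T. J. Tucker, M. E. Zieve, *Linear relations between polynomial orbits*, Duke Math. J. 161 (2012).

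[HS] F. Hu, J. Song, *Height growth of rational self-maps*, arXiv:2610.33570.

[KS] S. Kawaguchi, J. H. Silverman, *Dynamical canonical heights for Jordan blocks, arithmetic degrees of orbits, and nef canonical heights on abelian varieties*, Trans. Amer. Math. Soc. 368 (2016).

[Lan] S. Lang, *Integral points on curves*, Publ. Math. IHÉS 6 (1960).

[Poo] B. Poonen, *$p$-adic interpolation of iterates*, Bull. London Math. Soc. 46 (2014).

[Pös] J. Pöschel, *On invariant manifolds of complex analytic mappings near fixed points*, Exposition. Math. 4 (1986).

[San] K. Sano, *Growth rate of ample heights and the dynamical Mordell–Lang conjecture*, arXiv:1801.02831.

[Sie] C. L. Siegel, *Iteration of analytic functions*, Ann. of Math. 43 (1942).

[Zha] G.-R. Zhang, *Rank-two recurrence results for polynomials and questions of dynamical Mordell–Lang type*, arXiv:2605.27058.
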